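\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Edge of the Non-Backtracking Spectrum]{Characteristic Polynomials and the Edge of the Non-Backtracking Spectrum of Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the second-order correlations of the characteristic polynomial of the non-backtracking matrix of a sparse random graph and use them to locate the edge of the spectrum. For the Erd\H{o}s--R\'enyi graph with fixed mean degree $d>1$, we show that with high probability at least $n^c$ eigenvalues have modulus at least $\sqrt d-n^{-c}$. This proves the conjecture of Bordenave, Lelarge and Massouli\'e that the modulus of the second eigenvalue tends to $\sqrt d$. The result extends to stochastic block models and to adjacency matrices of sparse directed graphs.
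\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Fix $r\in\mathbb N$, $b<\infty$ and $\mu_0>1$. For each $n$, let $P=(p_{ij})$ be a symmetric $n\times n$ matrix such that
\begin{equation}\label{model}
0\le p_{ij}\le b/n,\qquad P\text{ has at most $r$ distinct rows},\qquad \mu:=\|P\|\ge\mu_0,
\end{equation}
where $\|\cdot\|$ is the operator norm. Let $G$ be the random graph on $\{1,\dots,n\}$ in which the edges $\{i,j\}$, $i\ne j$, are present independently with probabilities $p_{ij}$. Its non-backtracking matrix $B$ is indexed by the oriented edges of $G$ and has entries
$$
B_{(i,j),(k,l)}:=\begin{cases}1&\text{if } j=k \text{ and } l\neq i,\\ 0&\text{otherwise.}\end{cases}
$$
We list the eigenvalues of a matrix, with algebraic multiplicities, in such a way that $|\lambda_1|\ge|\lambda_2|\ge\dots$.

The choice $p_{ij}=d/n$ gives the Erd\H{o}s--R\'enyi graph, for which $\mu=d$. In this case, \textsc{Krzakala} et al.\ \cite{K+} predicted that the bulk of the spectrum of $B$ has radius $\sqrt d$. \textsc{Bordenave}, \textsc{Lelarge} and \textsc{Massouli\'e} \cite[Theorem~3]{BLM} proved that for fixed $d>1$, with probability tending to one,
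\begin{equation}\label{upperER}
\lambda_1(B)=d+o(1),\qquad |\lambda_2(B)|\le\sqrt d+o(1).
\end{equation}
They also treated stochastic block models in which the proportions of the types converge at a polynomial rate, the limiting mean progeny matrix is positively regular, and all types have the same limiting mean degree $d>1$. There $\mu\to d$. If $r_0$ is the number of eigenvalues of the mean progeny matrix whose square exceeds $d$, then by \cite[Theorem~4]{BLM}, with probability tending to one,
\begin{equation}\label{upperSBM}
|\lambda_{r_0+1}(B)|\le\sqrt d+o(1).
\end{equation}

It was conjectured in \cite{BLM} that the matching lower bound $|\lambda_2(B)|\ge\sqrt d-o(1)$ holds in (\ref{upperER}). For regular graphs, the corresponding statement is a consequence of the Alon--Boppana theorem. For irregular graphs, lower bounds are available for singular values of powers of $B$ (see \cite{BLM}), but these do not pass to the eigenvalues because $B$ is not normal. To the best of our knowledge, the conjecture has remained open for every fixed $d>1$. Our first result proves it in a quantitative form.

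\begin{theorem}\label{thm1}
Assume (\ref{model}). There are $c>0$ and $n_0$, depending only on $r,b,\mu_0$, such that for $n\ge n_0$, with probability at least $1-n^{-c}$, the matrix $B$ has at least $n^c$ eigenvalues of modulus at least $\sqrt\mu-n^{-c}$.
\end{theorem}

\begin{corollary}\label{cor1}
For the Erd\H{o}s--R\'enyi graph with mean degree $d>1$, we have
$$
|\lambda_k(B)|\longrightarrow\sqrt d\quad\text{in probability}
$$
for every fixed $k\ge2$. For the block models in (\ref{upperSBM}), this holds for every fixed $k>r_0$.
\end{corollary}

The same question arises for directed graphs. Let $\widetilde A$ be the $n\times n$ matrix whose $n^2$ entries are independent Bernoulli variables with means $p_{ij}$. For $p_{ij}=d/n$ with fixed $d>1$, it is known that with probability tending to one,
\begin{equation}\label{upperDir}
|\lambda_2(\widetilde A)|\le\sqrt d+o(1),
\end{equation}
see \textsc{Bordenave}, \textsc{Coste} and \textsc{Nadakuditi} \cite{BCN} and \textsc{Coste} \cite{Co}. This bound is sharp as well.

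\begin{theorem}\label{thm2}
Theorem \ref{thm1} remains true with $\widetilde A$ in place of $B$.
\end{theorem}

\begin{corollary}\label{cor2}
If $p_{ij}=d/n$ with $d>1$, then $|\lambda_k(\widetilde A)|\to\sqrt d$ in probability for every fixed $k\ge2$.
\end{corollary}

The upper bounds (\ref{upperER})--(\ref{upperDir}) are used only for the corollaries. We make no attempt to optimize $c$. We do not prove that a positive proportion of the eigenvalues lies near the edge, nor that the spectral distribution of $B$ converges.

We study second moments of the characteristic polynomial, following \textsc{G\"otze} and \textsc{K\"osters} \cite{GK} and \textsc{K\"osters} \cite{Ko}. For Wigner matrices, they expressed the second-order correlations of the characteristic polynomial by a closed generating function, and \cite{Ko} reads off the behaviour at the edge from a contour integral close to its dominant singularity. We find such a generating function for $B$, and its dominant singularity again marks the edge.

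Other related work is as follows. Second moments of characteristic polynomials were used to bound spectral radii from above by \textsc{Bordenave}, \textsc{Chafa\"i} and \textsc{Garc\'ia-Zelada} \cite{BCG} and in \cite{Co}, where the Taylor coefficients of fixed order are identified. A lower bound requires coefficients of growing order. \textsc{Han} and \textsc{Song} \cite{HS} derive circular laws from second moments, for independent entries with non-atomic laws and uniformly small variances. \textsc{Sah}, \textsc{Sahasrabudhe} and \textsc{Sawhney} \cite{SSS} proved that the spectral distribution of $\widetilde A$ converges when $p_{ij}=d/n$, and \textsc{Wang} and \textsc{Wood} \cite{WW} studied that of $B$ for growing degrees.

\section{Outline of the Proofs}

We treat both models together. Put $\rho:=\sqrt\mu$ and
$$
f(u)=\sum_{k\ge0}c_ku^k:=\det(I-uB)\quad\text{or}\quad\det(I-u\widetilde A),
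$$
in the undirected and the directed case, respectively. Let $\theta\in(0,1/4]$ be a small constant, and let $K$ be the even integer in $[n^\theta,n^\theta+2)$. The letter $C$ denotes constants which depend only on $r,b,\mu_0$, and not on $\theta$. They may change from line to line. Throughout, $\theta$ is sufficiently small and $n$ is sufficiently large in terms of $r,b,\mu_0,\theta$.

Write $\Delta(w):=\det(I-wP)$. In the undirected case, define
\begin{align}
\Phi(u,v)&:=\exp\Big(\sum_{\ell\ge3}\frac{\tr P^\ell}{2\ell}\big[(1-u^\ell)^2(1-v^\ell)^2-1\big]\Big)\label{Phi}\\
&\phantom{:}=e^{q(u,v)}\,\frac{\Delta(u)\,\Delta(v)\,\Delta(u^2v)\,\Delta(uv^2)}{\Delta(uv)^2\,\big(\Delta(u^2)\,\Delta(v^2)\,\Delta(u^2v^2)\big)^{1/2}}\,,\nonumber
\end{align}
where the polynomial $-q$ consists of the omitted terms $\ell=1,2$ of the sum. In the directed case, define $\Phi(u,v):=\Delta(u)\Delta(v)/\Delta(uv)$.

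\begin{proposition}\label{prop1}
For all $k,l\le K$,
$$
\big|\,\ee(c_kc_l)-[u^kv^l]\,\Phi(u,v)\,\big|\le K^Cn^{-1}\rho^{k+l}.
$$
Consequently, $\ee c_k^2\le K^C\mu^k$ for all $k\le K$.
\end{proposition}

Observe that the Perron eigenvalue, which dominates the traces of high powers, enters $\Phi$ through the factor $\Delta(u)\Delta(v)$. It is therefore a zero of $\Phi$, and the first singularities occur at $|u|=|v|=1/\rho$.

The next step is to show that the scale $\rho^K$ is not produced by rare events. For this we correlate $c_K$ with a centred count of cycles of length $K$.

\begin{proposition}\label{prop2}
We have $\pp\big(|c_K|\le n^{-1/6}\rho^K\big)\le K^Cn^{-1/6}$.
\end{proposition}

The last ingredient is deterministic. It is in the spirit of Jentzsch's theorem and of the power sum method of \textsc{Tur\'an} \cite{Tu}.

\begin{proposition}\label{prop3}
Let $h(z)=\prod_{j=1}^m(1-\zeta_jz)=\sum_kb_kz^k$, where $m\le n^2$ and $|\zeta_j|\le n$. Suppose that $|b_k|\le n$ for all $k\le K$ and that $|b_K|\ge1/n$. Then more than $n^{\theta/5}$ of the $\zeta_j$ satisfy $|\zeta_j|\ge1-n^{-\theta/5}$.
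\end{proposition}

To obtain Theorems \ref{thm1} and \ref{thm2}, take $h(z):=f(z/\rho)$, so that $\zeta_j=\lambda_j/\rho$ and $b_k=\rho^{-k}c_k$. Both $B$ and $\widetilde A$ have at most $n^2$ rows and row sums at most $n$. By Proposition \ref{prop1}, Markov's inequality and Proposition \ref{prop2}, the remaining hypotheses of Proposition \ref{prop3} hold with probability at least $1-K^Cn^{-1/6}$. This is at least $1-n^{-1/12}$ once $\theta$ is small. Since $\rho\le\sqrt b$, the theorems follow with $c:=\theta/6$. Corollaries \ref{cor1} and \ref{cor2} then follow from (\ref{upperER})--(\ref{upperDir}).

\section{The Proofs}

We begin with an expansion of $f$ in centred variables. It is a variant of the loop series of \textsc{Chertkov} and \textsc{Chernyak} \cite{CC}. For the relation between belief propagation and the Ihara zeta function, see \textsc{Watanabe} and \textsc{Fukumizu} \cite{WF}.

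A \emph{pair} $e$ is an unordered pair of distinct vertices in the undirected case, and an arbitrary ordered pair in the directed case. Let $A_e$ be the corresponding Bernoulli variable, and put
$$
X_e:=A_e-p_e,\qquad w_e:=\ee X_e^2=p_e(1-p_e).
$$
For a set $F$ of pairs, $X_F$, $w_F$ and $p_F$ denote the products over $F$. We will often use the estimates
\begin{equation}\label{powers}
(P^\ell)_{xy}\le C\mu^\ell/n,\qquad \tr P^\ell\le r\mu^\ell\qquad(\ell\ge1).
\end{equation}
The first holds because the rows of $P$ have Euclidean norm at most $b/\sqrt n$, and the second because $P$ has rank at most $r$.

Let $\xi_i,\bar\xi_i$ $(1\le i\le n)$ be anticommuting generators, and set $\nu_i:=\bar\xi_i\xi_i$ and $m_i:=1-\nu_i$. Write $\langle x\rangle$ for the coefficient of $\nu_1\cdots\nu_n$ in $x\prod_i(1+\nu_i)$. For any matrix $Z$, we then have $\det(I+Z)=\langle\exp\sum_{i,j}Z_{ij}\bar\xi_i\xi_j\rangle$.

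In the undirected case, the Ihara--Bass formula \cite{Ba} states that
$$
f(u)=(1-u^2)^{|E|}\det\Big(I+\frac{u^2D-uA}{1-u^2}\Big),
$$
where $A$, $D$ and $E$ are the adjacency matrix, the degree matrix and the edge set of $G$. Inside the determinant, add and subtract the matrix with entries
$$
t_{ij}:=up_{ij}/(1-u^2p_{ij}),
$$
and put $\tau:=\sum_{i,j}t_{ij}\bar\xi_i\xi_j$. A pair $e=\{i,j\}$ then contributes the factor
$$
(1-u^2A_e)\big(1+\alpha(\nu_i+\nu_j)+\beta s_e+(\alpha^2-\beta^2)\nu_i\nu_j\big),
$$
where $s_e:=\bar\xi_i\xi_j+\bar\xi_j\xi_i$, $\alpha:=u^2A_e/(1-u^2)$ and $\beta:=t_e-uA_e/(1-u^2)$. Checking the cases $A_e=0$ and $A_e=1$, we obtain, with $y_e:=2ut_e+u^2t_e^2$,
\begin{multline}\label{expU}
f(u)=\Big\langle e^{-\tau}\prod_i(1+t_{ii}\nu_i)\\
\times\prod_{e=\{i,j\}}\Big(1-\frac{uX_e}{1-u^2p_e}\,s_e-u^2A_em_im_j+(y_eA_e-t_e^2)\nu_i\nu_j\Big)\Big\rangle.
\end{multline}
In the directed case, we put $t_{ij}:=up_{ij}$ instead, and have simply
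\begin{equation}\label{expD}
f(u)=\Big\langle e^{-\tau}\prod_{e=(i,j)}\big(1-uX_e\bar\xi_i\xi_j\big)\Big\rangle.
\end{equation}
In both cases the matrix $(t_{ij})$ has rank at most $r$, so $\tau^{r+1}=0$. Hence, when expanding $e^{-\tau}=\prod_{i,j}(1-t_{ij}\bar\xi_i\xi_j)$, we may and do keep only the terms with at most $r$ non-trivial factors.

Now substitute $A_e=X_e+p_e$ and multiply out. Each resulting term will be called a \emph{configuration} $\omega$. It is a product of items from the following table. The last column bounds the coefficient of the item, without $X_e$, on the circle $|u|=1/\rho$.
\begin{center}\small
\begin{tabular}{llll}
item & factor & edges & bound\\ \hline
random arc & $-u(1-u^2p_e)^{-1}X_e\bar\xi_i\xi_j$ & one random & $(1+C/n)/\rho$\\
random bond & $-u^2X_em_im_j$ & one random & $1/\rho$\\
random dimer & $y_eX_e\nu_i\nu_j$ & one random, one private & $C/n$\\
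mean bond & $-u^2p_em_im_j$ & one private & $p_e/\mu$\\
mean dimer & $(y_ep_e-t_e^2)\nu_i\nu_j$ & two private & $C/n^2$\\
loop & $t_{ii}\nu_i$ & one private & $C/n$\\
mean arc & $-t_{ij}\bar\xi_i\xi_j$ & one private & $C/n$
\end{tabular}
\end{center}
Each pair carries at most one of the first five items, and there are at most $r$ mean arcs. In the directed case, only random arcs (with coefficient $-u$) and mean arcs occur.

We regard $\omega$ as a multigraph without isolated vertices, in which each item supplies the edges listed in the third column. Loops count twice in degrees. Let $F(\omega)$ be the set of pairs carrying a random edge. Then
\begin{equation}\label{expansion}
f(u)=\sum_\omega a_\omega(u)\,X_{F(\omega)}
\end{equation}
with deterministic functions $a_\omega$. Put $a_k(\omega):=[u^k]a_\omega(u)$ and $\|\omega\|:=\max_{|u|=1/\rho}|a_\omega(u)|$, so that $|a_k(\omega)|\le\rho^k\|\omega\|$. We discard all $\omega$ with $a_\omega=0$. The remaining ones have the following properties.

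\begin{itemize}
\item[(a)] If $a_k(\omega)\ne0$, then $\omega$ has at most $k$ edges, and fewer if it contains a bond.
\item[(b)] Every vertex has degree at least two. At a vertex of degree two, we see either two bonds, or an incoming and an outgoing arc, or a dimer, or a loop.
\item[(c)] $\|\omega\|$ is at most the product of the bounds in the table times $\prod_x(\deg x-1)$.
\end{itemize}

Property (a) is read off from the powers of $u$. For (b) and (c), use $m_i^q=1-q\nu_i$, $m_i\xi_i=\xi_i$ and $m_i\bar\xi_i=\bar\xi_i$. A vertex that meets $q$ bonds and nothing else contributes the factor $1-q$ to $\langle\cdot\rangle$. Any other vertex must receive exactly one $\bar\xi_i$ and one $\xi_i$ from the items other than bonds, and then it contributes only a sign.

For $2\le j\le4$, call a tuple $(\omega_1,\dots,\omega_j)$ \emph{admissible} if each $\omega_i$ has at most $K$ edges and each pair in $F:=\bigcup_iF(\omega_i)$ lies in at least two of the sets $F(\omega_i)$. Superpose the $\omega_i$, identifying random edges on the same pair and keeping all private edges distinct. The resulting multigraph $U$ has minimum degree at least two. Its \emph{excess} $g$, the number of edges minus the number of vertices, is therefore non-negative. It vanishes if and only if $U$ is a union of vertex-disjoint cycles.

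\begin{lemma}\label{count}
The sum of $p_F\prod_i\|\omega_i\|$ over all admissible tuples of excess $g$ is at most $K^{C(g+1)}n^{-g}$. In particular, the sum over all $g\ge1$ is at most $K^C/n$.
\end{lemma}

\begin{proof}
Label each edge of $U$ by the configurations that use it and by its role in each of them, including the direction of arcs. The labelled multigraph determines the tuple. A private edge has one user, and a random edge has at least two.

By (c), we may distribute the weight over the edges and vertices of $U$. Call an edge $e$ \emph{regular} if it is a mean bond, or a random edge that belongs to no dimer. A regular edge has weight at most $(1+C/n)\,p_e/\mu$. For random edges, this is because there are at least two users, each contributing at most $(1+C/n)/\rho\le1$. Every other edge can be given weight $C/n$. Since $\sum_x(\deg_Ux-2)=2g$, the vertex factors contribute at most $\prod_x(\deg_Ux-1)^4\le2^{8g}$.

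Cut $U$ at its vertices of degree at least three. This leaves components of $U$ which are cycles, together with \emph{chains}, that is, paths whose interior vertices have degree two. The two ends of a chain may coincide.

By (b), two edges meeting at a vertex of degree two in $U$ have the same users. Thus they are both random or both private, and the label of one determines the label of the other. It follows that each chain or cycle has at most $C$ labellings. It also follows that it either consists of regular edges, or has length at most $\max(r,2)$. Indeed, a non-regular edge belongs to a dimer, a loop or a mean arc, and a mean arc can only be continued by mean arcs of the same configuration.

Fix the ends $x,y$ and the length $\ell\le4K$ of a chain, and sum over its interior vertices. For a regular chain, (\ref{powers}) gives at most
$$
(1+C/n)^\ell\,(P^\ell)_{xy}/\mu^\ell\le C/n.
$$
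For any other chain we get at most $n^{\ell-1}(C/n)^\ell$, which is again $O(1/n)$ because $\ell$ is bounded. In the same way, all cycles of length $\ell$ together have weight at most $C/\ell$. Summing over the possible sets of cycle components therefore gives a factor of at most $\exp\big(\sum_{\ell\le4K}C/\ell\big)\le K^C$. This settles the case $g=0$.

If $g\ge1$, there are $v\le2g$ vertices of degree at least three and $v+g\le3g$ chains. Since $g\le4K$, the number $v$, the incidences of the chains, their lengths and their labels can be chosen in at most
$$
2g\,(2g)^{6g}(4CK)^{3g}\le K^{Cg}
$$
ways. Summation over the $v$ vertices and over the interiors of the chains gives at most $n^v(C/n)^{v+g}$. This proves the first assertion. The second follows by summing a geometric series, since $K^C\le n/2$ for small $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
By (\ref{expansion}), (a) and independence,
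$$
\ee(c_kc_l)=\sum_{(\omega,\omega')\text{ admissible}}a_k(\omega)\,a_l(\omega')\,w_F.
$$
By Lemma \ref{count}, the terms with $g\ge1$ contribute at most $K^Cn^{-1}\rho^{k+l}$.

Consider the terms with $g=0$, first in the undirected case. Replace $w_e$ by $p_e$, the denominators $1-u^2p_e$ by $1$, and the coefficient of a mean dimer by $u^2p_e^2$. Do the same for $\omega'$, to which we attach the variable $v$. On the torus $|u|=|v|=1/\rho$, each replacement changes a factor by $1+O(1/n)$. By Cauchy's formula and the case $g=0$ of Lemma \ref{count}, the total error is again at most $K^Cn^{-1}\rho^{k+l}$.

The weight now factorizes over the components of $U$, which are as follows.
\begin{itemize}
\item A cycle $\gamma$ of $\ell\ge3$ random edges. In $\omega$ it consists either of bonds or of arcs in one of two orientations, and likewise in $\omega'$. Its total weight is $p_\gamma(u^{2\ell}-2u^\ell)(v^{2\ell}-2v^\ell)$.
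\item A cycle $\gamma$ of $\ell\ge3$ mean bonds of $\omega$, a mean dimer of $\omega$, or a loop of $\omega$. The weights are $p_\gamma u^{2\ell}$, $u^2p_e^2$ and $up_{ii}$, respectively.
\item Cycles of mean arcs of $\omega$. The sum over all vertex-disjoint systems of such cycles is $\Delta(u)$.
\item The analogues of the last two kinds for $\omega'$.
\end{itemize}
Hence the remaining sum consists of those terms in the expansion of the coefficient of $u^kv^l$ in
\begin{equation}\label{closed}
N(u)\,N(v)\,\exp\Big(\sum_{\ell\ge3}\frac{\tr P^\ell}{2\ell}(u^{2\ell}-2u^\ell)(v^{2\ell}-2v^\ell)\Big)
\end{equation}
in which no vertex is repeated. Here the traces are expanded as sums over closed walks, and
$$
N(u):=\Delta(u)\exp\Big(u\tr P+\tfrac12u^2\tr P^2+\sum_{\ell\ge3}\frac{\tr P^\ell}{2\ell}u^{2\ell}\Big).
$$
The terms of this coefficient involve at most $2K$ vertex positions. By (\ref{powers}), their absolute values add up to at most $K^C\rho^{k+l}$, and forcing two given positions to coincide improves this bound by a factor $C/n$. Thus the terms with a repeated vertex contribute at most $K^Cn^{-1}\rho^{k+l}$. Finally, (\ref{closed}) equals (\ref{Phi}), because $\Delta(u)=\exp(-\sum_{\ell\ge1}u^\ell\tr P^\ell/\ell)$.

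In the directed case, the components are cycles of mean arcs and directed cycles $\gamma$ of $\ell\ge1$ random edges, the latter with weight $p_\gamma(uv)^\ell$. The same argument gives $\Delta(u)\Delta(v)/\Delta(uv)$.

For the second assertion, note that $\Phi$ is analytic for $|u|,|v|<1/\rho$, and that $|\Delta(w)|\ge K^{-r}$ for $|w|\le(1-1/K)/\mu$. Hence $|\Phi|\le K^C$ on the torus $|u|=|v|=(1-1/K)/\rho$. Integration over this torus yields $|[u^kv^k]\Phi|\le K^C\mu^k$ for $k\le K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
We use the concentration inequality technique of Stein's method (see \cite{CGS}), with discrete gradients as in \textsc{Nourdin}, \textsc{Peccati} and \textsc{Reinert} \cite{NPR}.

Let $\gamma$ range over the simple cycles of length $K$ on $\{1,\dots,n\}$, viewed as sets of pairs. Such a cycle has $\kappa$ orientations, where $\kappa=2$ in the undirected case and $\kappa=1$ in the directed case. Each orientation is a configuration $\omega$ of random arcs with $a_K(\omega)=-1$, so that $\|\omega\|\ge\rho^{-K}$. By (a) and (b), these are the only configurations with $F(\omega)\supset\gamma$ and $a_K(\omega)\neq0$.

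For a function $H$ of the graph, let $\partial_eH:=H|_{A_e=1}-H|_{A_e=0}$. On a multilinear polynomial in the centred variables, $\partial_e$ is the derivative with respect to $X_e$. Put
$$
Y:=\rho^{-K}c_K,\qquad V:=\rho^{-K}\sum_\gamma X_\gamma,\qquad \Gamma:=\sum_ew_e\,\partial_eV\,\partial_eY.
$$
We need two facts.

\medskip
\noindent\emph{Claim 1:} $|\ee\Gamma|\ge1/2$ and $\ee V^2\le r$.

\smallskip
\noindent\emph{Claim 2:} $\Var\Gamma\le K^C/n$ and $\sum_ew_e\,\ee(\partial_eV)^4\le K^C/n$.
\medskip

We first deduce the proposition from these claims. For $\delta>0$, let $\varphi$ be the odd function whose derivative equals $1$ on $[0,\delta]$, vanishes on $[2\delta,\infty)$, and is linear in between. Then $|\varphi|\le2\delta$ and $|\varphi'(x)-\varphi'(y)|\le(|x-y|/\delta)^{1/2}$. Consequently,
$$
\big|\partial_e\varphi(Y)-\varphi'(Y)\,\partial_eY\big|\le\delta^{-1/2}|\partial_eY|^{3/2}.
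$$
Since $KV=\sum_eX_e\,\partial_eV$ and $\ee(X_eH)=w_e\,\ee\,\partial_eH$, we have
$$
K\,\ee\big(V\varphi(Y)\big)=\sum_ew_e\,\ee\big(\partial_eV\,\partial_e\varphi(Y)\big).
$$
By H\"older's inequality, it follows that
$$
\big|\ee\big(\varphi'(Y)\Gamma\big)\big|\le2\delta K\sqrt r+\delta^{-1/2}\Big(\sum_ew_e\,\ee(\partial_eV)^4\Big)^{1/4}\Big(\sum_ew_e\,\ee(\partial_eY)^2\Big)^{3/4}.
$$
By (a), $Y$ has degree at most $K$ in the $X_e$. Orthogonality and Proposition \ref{prop1} therefore give $\sum_ew_e\,\ee(\partial_eY)^2\le K\,\ee Y^2\le K^C$. As $0\le\varphi'\le1$, we conclude that
\begin{align*}
\tfrac12\,\pp(|Y|\le\delta)\le|\ee\Gamma|\;\ee\varphi'(Y)
&\le\big|\ee\big(\varphi'(Y)\Gamma\big)\big|+(\Var\Gamma)^{1/2}\\
&\le K^C\big(\delta+\delta^{-1/2}n^{-1/4}+n^{-1/2}\big).
\end{align*}
The choice $\delta:=n^{-1/6}$ gives the proposition.

\medskip
\emph{Proof of Claim 1:}
The coefficient of $X_\gamma$ in $c_K$ is $-\kappa$. By orthogonality,
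\begin{equation}\label{meanGamma}
\ee\Gamma=-\kappa K\mu^{-K}\sum_\gamma w_\gamma,\qquad \ee V^2=\mu^{-K}\sum_\gamma w_\gamma.
\end{equation}
Now $\kappa K\sum_\gamma p_\gamma$ is the contribution to $\tr P^K$ of the closed walks without a repeated vertex. By (\ref{powers}), the other closed walks contribute at most
$$
K\sum_{j=1}^{K-1}\sum_x(P^j)_{xx}(P^{K-j})_{xx}\le CK^2\mu^K/n.
$$
Since $K$ is even, $\mu^K\le\tr P^K\le r\mu^K$. Moreover, $(1-b/n)^Kp_\gamma\le w_\gamma\le p_\gamma$. Both assertions follow.

\medskip
\emph{Proof of Claim 2:}
By (\ref{expansion}),
$$
\Gamma=\mu^{-K}\sum_{\gamma,\,\omega}\ \sum_{e\in\gamma\cap F(\omega)}a_K(\omega)\,w_e\,X_{\gamma\setminus e}\,X_{F(\omega)\setminus e}.
$$
Thus $\ee\Gamma^2$ is a sum over $(\gamma,\omega,e,\gamma',\omega',e')$. We regard $\gamma$ and $\gamma'$ as configurations by fixing an orientation of each.

The expectation factorizes over the pairs, and it vanishes if some pair lies in exactly one of the sets $\gamma,F(\omega),\gamma',F(\omega')$. Hence only admissible quadruples contribute. Each pair $h$ in the union $F$ of these four sets gives a factor of modulus at most $p_h$. For $h\in\{e,e'\}$ this is due to the factor $w_h$, and otherwise it is due to the bound $|\ee X_h^j|\le p_h$ for $j\ge2$. Therefore each term is at most $p_F\|\gamma\|\,\|\omega\|\,\|\gamma'\|\,\|\omega'\|$ in modulus. There are at most $K^2$ choices for $(e,e')$, so by Lemma \ref{count} the terms with $g\ge1$ add up to at most $K^C/n$.

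Suppose that $g=0$. Then $\gamma$ is a component of $U$. The configuration $\omega$ shares the edge $e$ with $\gamma$, so by (b) it contains all of $\gamma$. Hence $\omega$ is an orientation of $\gamma$. Likewise, $\omega'$ is an orientation of $\gamma'$. The two cycles are either vertex-disjoint or equal. The disjoint ones contribute
$$
\kappa^2K^2\mu^{-2K}\sum_{\gamma,\gamma'\text{ disjoint}}w_\gamma w_{\gamma'}\le(\ee\Gamma)^2
$$
by (\ref{meanGamma}). The equal ones contribute at most
$$
4K^2\mu^{-2K}\sum_\gamma p_\gamma\le4rK\mu_0^{-K}\le1/n,
$$
because $\mu_0>1$ and $K\ge n^\theta$. This proves the bound on $\Var\Gamma$.

Similarly, $\sum_ew_e\,\ee(\partial_eV)^4$ is a sum over $e$ and over admissible quadruples of cycles through $e$. Each term is at most $\rho^{-4K}p_F$ in modulus. By Lemma \ref{count}, the terms with $g\ge1$ contribute at most $K^C/n$. If $g=0$, the four cycles coincide, and these terms contribute at most $K\mu^{-2K}\sum_\gamma p_\gamma\le1/n$. This proves Claim 2, and with it the proposition.
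\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Put $\varepsilon:=n^{-\theta/5}$ and $L:=\sqrt K\ge n^{\theta/2}$. Call $\zeta_j$ \emph{large} if $|\zeta_j|\ge1-\varepsilon$, and assume for a contradiction that at most $1/\varepsilon$ of the $\zeta_j$ are large. Let $h_0$ be the product of the factors $1-\zeta_jz$ with large $\zeta_j$. For $|z|\le e^{\varepsilon/2}$, we can write
\begin{equation}\label{logcoeff}
h=h_0\,e^{\psi},\qquad\psi(z)=\sum_{k\ge1}\psi_kz^k,\qquad|\psi_k|\le n^2e^{-\varepsilon k}.
\end{equation}
The function $M(s):=\sum_k|\psi_k|s^k$ is continuous on $[0,e^{\varepsilon/2}]$ and vanishes at $0$. Let $s>0$ be the largest point of this interval at which $M(s)\le L$.

On $|z|=s$, we have $|h|\le(1+2n)^{1/\varepsilon}e^L\le e^{2L}$. Hence
\begin{equation}\label{cauchy}
|b_k|\le e^{2L}s^{-k}\qquad(k\ge0).
\end{equation}
Taking $k=K=L^2$ and using $|b_K|\ge1/n$, we find that $s\le e^{3/L}<e^{\varepsilon/2}$. By the maximality of $s$, this forces $M(s)=L$.

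Next let $|z|\le se^{-3/L}$, so that $|z|\le1$. Using the hypothesis for $k\le K$ and (\ref{cauchy}) for $k>K$, we get
$$
|h(z)|\le(K+1)n+\sum_{k>K}e^{2L-3k/L}\le n^2.
$$
Choose $s_1\in[se^{-4/L},se^{-3/L}]$ such that $|\log(s_1|\zeta_j|)|\ge\varepsilon/(4L)$ for every large $\zeta_j$. This is possible because the excluded values of $\log s_1$ have total length at most $1/(2L)$. On the circle $|z|=s_1$, each factor of $h_0$ has modulus at least $\varepsilon/(8L)\ge1/n$, and so $\operatorname{Re}\psi\le3\varepsilon^{-1}\log n$ there. Since $\psi(0)=0$, Carath\'eodory's inequality gives
\begin{equation}\label{cara}
|\psi_k|\,s_1^k\le6\varepsilon^{-1}\log n\qquad(k\ge1).
\end{equation}

Let $k_0:=8\varepsilon^{-1}\log n$, which is at most $L$. For $k\le k_0$, we use (\ref{cara}) and $(s/s_1)^k\le e^4$. For $k>k_0$, we use (\ref{logcoeff}). It follows that
$$
M(s)\le48e^4\varepsilon^{-2}(\log n)^2+n^2\sum_{k>k_0}e^{-\varepsilon k/2}\le48e^4n^{2\theta/5}(\log n)^2+1<L.
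$$
This contradicts $M(s)=L$.
\end{proof}

\end{document}
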